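\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\fbox{#1}\par\nopagebreak\smallskip}

\begin{document}

\title{Decoupling for semialgebraic sets and smooth manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\delta$-neighbourhood of a semialgebraic set decouples into parallelograms lying within $O(\delta)$ of the set, uniformly over sets of bounded complexity. As a consequence, every smooth $k$-dimensional manifold, of any codimension, has an $\ell^p(L^p)$ decoupling into flat pieces for $2\le p\le 2(k+2)/k$. We also prove $\ell^2(L^p)$ decoupling for smooth convex hypersurfaces in every dimension. No lower bound on curvature is assumed. For polynomial graphs this makes the conclusion of the degeneracy locating principle of Li and Yang unconditional, and it settles their decoupling conjectures.
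\end{abstract}

\maketitle

\section{Introduction}

Decoupling inequalities go back to the work of Wolff \cite{Wolff} on local smoothing. Bourgain and Demeter \cite{BD15,BD17} found their sharp form for hypersurfaces of nonzero Gaussian curvature, and an iteration of Pramanik and Seeger \cite{PS} carries this over to the light cone. When the curvature may vanish, the choice of pieces becomes part of the problem. Following Bourgain, Demeter and Kemp \cite{BDK}, one asks for pieces that are flat at the given scale.

Li and Yang \cite{LY24} gave two general reductions for this problem, a radial principle and a degeneracy locating principle. The latter \cite[Theorem 3.19]{LY24} starts from a measure of degeneracy, such as $\det D^2\phi$, and assumes three decoupling inequalities: one for its sublevel sets, one for manifolds on which it vanishes identically, and one for manifolds on which it is bounded below. The second assumption is the obstacle. In \cite{LY25b} it is verified for polynomials in three variables, by means of a classification of polynomials with vanishing Hessian determinant that is not available in general.

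Table \ref{tab} summarises the main earlier results for hypersurfaces. The general case, including $\ell^2$ decoupling under convexity, is conjectured in \cite[Conjecture 1.7]{LY25a} and \cite[Conjecture 1.7]{LY25b}. A version of the $\ell^p$ conjecture was posed earlier by Guth, Maldague and Oh \cite{GMO}.

\begin{table}[h!]
\centering\small
\begin{tabular}{|l|l|l|}
\hline Results & $n$ & Hypersurfaces in $\R^n$\\
\hline Bourgain--Demeter \cite{BD15,BD17} & all & nonzero Gaussian curvature; the cone\\
\hline Yang \cite{Yang} & $2$ & all smooth curves\\
\hline Li--Yang \cite{LY21}; & $3$ & all smooth surfaces\\
Guth--Maldague--Oh \cite{GMO} & &\\
\hline Li--Yang \cite{LY24,LY25a} & all & certain radial or separable hypersurfaces\\
\hline Li--Yang \cite{LY25b} & $4$ & all smooth hypersurfaces ($\ell^p$)\\
 & $5$ & graphs of homogeneous polynomials ($\ell^p$)\\
\hline This paper & all & all smooth ($\ell^p$); all smooth convex ($\ell^2$)\\
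\hline
\end{tabular}
\caption{Decoupling into flat pieces.}\label{tab}
\end{table}

We prove both conjectures of Li and Yang. The $\ell^p$ statement is obtained in greater generality than was conjectured: the codimension is arbitrary, and in the semialgebraic case singularities are allowed. The only decoupling theorems we assume are those of \cite{BD15,BD17}.

\subsection{Decoupling inequalities}
Put $p_k=2(k+2)/k$ and $p_0=\infty$. Throughout, $2\le p<\infty$. Test functions are Schwartz functions whose \emph{spectrum}, that is, Fourier support, is compact.

For a finite indexed family $\Theta$ of subsets of $\R^n$ and $q\in\{2,p\}$, let $\Dec_{p,q}(\Theta)$ be the least constant such that
\[
\Big\|\sum_{\theta}f_\theta\Big\|_p\le \Dec_{p,q}(\Theta)\,(\#\Theta)^{\frac12-\frac1q}\Big(\sum_\theta\|f_\theta\|_p^q\Big)^{1/q}
\]
whenever each $f_\theta$ has spectrum in $\theta$. This is the normalisation of \cite{LY24}. The triangle and H\"older inequalities give
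\begin{equation}\label{eq:trivial}
\Dec_{p,q}(\Theta)\le(\#\Theta)^{1/2},\qquad \Dec_{p,q}\Big(\bigsqcup_i\Theta_i\Big)\le\sum_i\Dec_{p,q}(\Theta_i).
\end{equation}
A set $\omega\sub\R^k$ is \emph{$(\phi,\delta)$-flat} if $\phi$ is within $\delta$ of an affine map on $\omega$. Neighbourhoods, dilates and widths are defined in Section \ref{sec:notation}.

\begin{defn}\label{def:cover}
Let $\phi:[-2,2]^k\to\R^{n-k}$ be smooth. We say that \emph{$\ell^q(L^p)$ decoupling holds for $\phi$} if for each $\eps>0$ there is $C$ with the following property. For $0<\delta<C^{-1}$, the cube $[-1,1]^k$ has a cover $\cR$ by $(\phi,\delta)$-flat parallelograms $\omega\sub[-2,2]^k$ of width at least $\delta$, such that for all $\mu\ge1$,
\[
\sum_{\omega\in\cR}1_{\mu\omega}\le C\mu^C,\qquad
\Dec_{p,q}\big(\{N^\phi_{\mu\delta}(\mu\omega)\}_{\omega\in\cR}\big)\le C\mu^C\delta^{-\eps}.
\]
We say that it holds \emph{uniformly} if $C$ depends only on $n,p,\eps$ and an upper bound for $\|\phi\|_{C^m}$, where $m=m(n,\eps)$.
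\end{defn}

Since it allows dilates, this implies decoupling in the sense of \cite[Definition 1.3]{LY24}, with an overlap function independent of $\delta$.

\subsection{Decoupling for semialgebraic sets}
A semialgebraic set has \emph{complexity at most $\Delta$} if it is defined by sign conditions on at most $\Delta$ polynomials of degree at most $\Delta$.

\begin{thm}\label{thm:main}
Let $0\le k\le n$, $2\le p\le p_{\min(k,n-1)}$, $\Delta\ge1$ and $\eps>0$. There is a function $B(\mu)=C\mu^C$, with $C=C(n,p,\Delta,\eps)$, such that the following holds.

Let $Y\sub[-1,1]^n$ be semialgebraic, of dimension at most $k$ and complexity at most $\Delta$, and let $0<\delta<1$. Then $N_\delta(Y)$ has a finite cover $\cR=\bigsqcup_i\cR_i$ by parallelograms of width at least $\delta$ such that, for all $\mu\ge1$:
\begin{enumerate}[label=(\alph*)]
\item $\mu R\sub N_{B(\mu)\delta}(Y)$ for every $R\in\cR$;
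\item $\sum_{R\in\cR}1_{\mu R}\le B(\mu)$;
\item $\Dec_{p,p}(\mu\cR)\le\sum_i\Dec_{p,p}(\mu\cR_i)\le B(\mu)\delta^{-\eps}$;
\item within each $\cR_i$, volumes differ by a factor of at most $C\delta^{-\eps}$.
\end{enumerate}
\end{thm}

{\it Remarks.}
\begin{itemize}
\item By (c) and (d), each of a few subfamilies of nearly equal volumes decouples with its own cardinality. So the estimate does not come from inflating $\#\cR$ with small pieces.
\item The exponent $p_k$ cannot be increased. For a paraboloid in $\R^{k+1}$, (a) forces $|R|\lesssim\delta^{1+k/2}$. Testing (c) on functions whose Fourier transforms are nonnegative bumps adapted to the $R$, and using (d), gives $\delta^{1/2}\lesssim\delta^{(1+k/2)(1/2-1/p)-O(\eps)}$. Hence $p\le p_k$.
\end{itemize}

\subsection{Decoupling for convex hypersurfaces}

\begin{thm}\label{thm:convex}
For $k\ge1$ and $2\le p\le p_k$, $\ell^2(L^p)$ decoupling holds uniformly for all smooth convex $\phi:[-2,2]^k\to\R$. The parallelograms may be taken of width $\gtrsim\delta^{1/2}$.
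\end{thm}

\subsection{Corollaries}

\begin{cor}[Smooth manifolds]\label{cor:smooth}
For $1\le k<n$ and $2\le p\le p_k$, $\ell^p(L^p)$ decoupling holds uniformly for all smooth $\phi:[-2,2]^k\to\R^{n-k}$.
\end{cor}

\begin{cor}[Sublevel sets]\label{cor:sublevel}
Let $Q$ be a polynomial of degree at most $d$ with $|Q|\le1$ on $[-1,1]^n$, and let $2\le p\le p_{n-1}$. For $\eps>0$ and $0<\delta<1$, the set $\{x\in[-1,1]^n:|Q(x)|\le\delta\}$ is covered by parallelograms of width at least $\delta$ which satisfy (b) and (c) and on which $|Q|\lesssim\delta$. The constants depend only on $n,d,p,\eps$.
\end{cor}

\begin{proof}
Take this set as $Y$ in Theorem \ref{thm:main}, with $k=n$. Since $Q$ is Lipschitz on bounded sets, (a) gives $|Q|\lesssim\delta$ on each parallelogram.
\end{proof}

The two corollaries contain the statements $U(n)$, $Z(n)$ and $S(n)$ of \cite[Conjecture 1.7]{LY25b} for every $n$. Together with Theorem \ref{thm:convex} they prove \cite[Conjecture 1.7]{LY25a}.

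They also give the conclusion of the degeneracy locating principle, without its three decoupling assumptions, for the family of all polynomial graphs of bounded degree, with flatness in dimension $k$ and $q=p\le p_k$. We do not treat flatness in dimensions above $k$, or covers of a prescribed shape, both of which that principle allows.

\subsection{Ideas of the proofs}
The natural $\delta$-flat box at a point $x$ is the unit ball of the quadratic form $I+|D^2\phi(x)|/\delta$. We first show that these boxes decouple, whatever the rank and signature of $D^2\phi$, if $D^3\phi$ obeys a certain bound. The proof is an iteration of Pramanik--Seeger type, as in \cite[Section 2]{LY24}. The bound is an indefinite analogue of the self-concordance condition of Nesterov and Nemirovskii \cite{NN}.

The main observation is that every semialgebraic function obeys this bound outside a set of small measure. This follows from the symmetry of $D^3\phi$ and an elementary derivative estimate of the kind behind the Yomdin--Gromov lemma \cite{Gromov}. It removes the need for any classification. As in \cite{LY21,LY24}, we then decouple the exceptional set and repeat. We measure progress by the volume of that set, so the process stops after boundedly many rounds.

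Composing $\ell^p$ inequalities needs care. A subfamily need not decouple with its own cardinality, as the caps along a line in a hyperbolic paraboloid show. For this reason we do not use the pigeonholing in \cite[Proposition 5.16]{LY24}. We carry volume weights, which multiply exactly, and convert them to cardinalities at the end.

For Theorem \ref{thm:convex} we use the caps of Bruna, Nagel and Wainger \cite{BNW}, and stratify by the rank of the gradient map. Treating strata at a rapidly decreasing sequence of scales is a known device in decoupling; compare \cite{GZK}. In both theorems, smooth functions are reduced to polynomials by Taylor approximation, as in \cite{LY21}.

\subsection{Outline of the paper}
Section \ref{sec:hessian} proves decoupling into the boxes determined by the Hessian. Section \ref{sec:semi} proves Theorem \ref{thm:main} and Corollary \ref{cor:smooth}. Section \ref{sec:convex}, which is independent of these two sections, proves Theorem \ref{thm:convex}. The standard facts we use are collected in Section \ref{sec:appendix}.

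\subsection{Notation}\label{sec:notation}
\begin{enumerate}
\item $a\lesssim b$ and $a=O(b)$ mean $|a|\le Cb$, and $a\sim b$ means $a\lesssim b\lesssim a$. Symmetric matrices are identified with quadratic forms and ordered accordingly.
\item $\B(x,r)$ is a closed ball, and $N_\delta(Y)=Y+\B(0,\delta)$. The vertical neighbourhood $N^\phi_\delta(\omega)$ consists of the $(x,t)$ such that $x\in\omega$ lies in the domain of $\phi$ and $|t-\phi(x)|_\infty\le\delta$.
\item A \emph{parallelogram} $R$ is the image of a cube under an affine bijection. Its \emph{width} is the radius of the largest ball it contains. We write $\mu R$ for its concentric dilate, and $\mu\cR=\{\mu R\}_{R\in\cR}$.
\item For a positive definite $G$, put $|v|_G=(v^TGv)^{1/2}$. Given a field $x\mapsto G(x)$ of such forms, a set $P$ is \emph{$c$-separated} if $\max(|x-y|_{G(x)},|x-y|_{G(y)})\ge c$ for all distinct $x,y\in P$.
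\item A \emph{net} of a set $S$ is a maximal $\frac12$-separated subset $P$. To each $y\in S$ we assign a \emph{parent} $x\in P$ for which both distances above are less than $\frac12$, and we call $y$ a \emph{child} of $x$.
\end{enumerate}

\section{The Hessian principle}\label{sec:hessian}

\subsection{Setup}
For $k\times k$ matrices $G>0$ and $H=H^T$, let $\br H_G$ be the unique positive definite solution $X$ of
\begin{equation}\label{eq:bracket}
XG^{-1}X=G+HG^{-1}H.
\end{equation}
Thus $\br H_I=(I+H^2)^{1/2}$ and $\br{A^THA}_{A^TGA}=A^T\br H_GA$ for invertible $A$. It follows that
\begin{equation}\label{eq:basic}
G\le\br H_G,\qquad \pm H\le\br H_G,\qquad \br H_{L^2G}=L^2\br{H/L^2}_G.
\end{equation}
Moreover,
\begin{equation}\label{eq:stable}
c^{-1}G\le G'\le cG\quad\Longrightarrow\quad \br H_{G'}\le c\br H_G.
\end{equation}
Indeed, we may take $G=I$. Then $X=\br H_{G'}$ satisfies $X^2\le cX(G')^{-1}X\le c^2(I+H^2)$, and the square root is operator monotone.

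\begin{defn}
A real function $\psi$ is \emph{$(G,\eta)$-controlled at $y$} if it is $C^3$ near $y$ and, for every $\sigma\ge1$ and all $v_1,v_2,v_3\in\R^k$,
\[
|D^3\psi(y)(v_1,v_2,v_3)|\le\eta\sigma|v_1|_g|v_2|_g|v_3|_g,\qquad\text{where } g=\br{D^2\psi(y)/\sigma}_G.
\]
\end{defn}

By \eqref{eq:stable} and \eqref{eq:basic}, such a function is also $(G',O(\eta))$-controlled at $y$ if $G'\sim G$, and $(L^2G,\eta/L)$-controlled at $y$ if $L\ge1$.

\subsection{Statement of theorem}

\begin{thm}[Hessian principle]\label{thm:hessian}
Fix $A\ge1$, an integer $J\ge1$, $0\le r\le k$ and $2\le p\le p_r$. Let $\eta>0$ be small enough in terms of $A,J,k,p$. Suppose that at every point of a convex set $\Omega\sub\R^k$ the function $\psi$ is $(G,\eta)$-controlled, $D^2\psi$ has rank at most $r$, and $\pm D^2\psi\le\eta^{-J}G$. Put $g_x=\br{D^2\psi(x)}_G$.

Let $P\sub\Omega$ be finite, $A^{-1}$-separated for the field $g_x$, and of $G$-diameter at most $A$. If $f_x$ has spectrum in $N_1^\psi(\{y\in\Omega:|y-x|_{g_x}\le A\})$ for each $x\in P$, then
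\[
\Big\|\sum_{x\in P}f_x\Big\|_p\le\eta^{-k^2-1}\Big(\sum_{x\in P}\Big(\frac{\det g_x}{\det G}\Big)^{\frac{p-2}4}\|f_x\|_p^p\Big)^{1/p}.
\]
\end{thm}

It is essential that the power of $\eta$ does not depend on $J$.

\subsection{Proof of Theorem \ref{thm:hessian}}
Write $H=D^2\psi$ and $g_{x,\sigma}=\br{H(x)/\sigma}_G$, with norm $|\cdot|_{x,\sigma}$.

\begin{lem}\label{lem:slow}
Let $\psi$ be $(G,\eta)$-controlled on a convex set $\Omega$. If $x,y\in\Omega$, $\sigma\ge1$ and $|y-x|_{x,\sigma}\le(4k\eta)^{-1}$, then $\frac12g_{x,\sigma}\le g_{y,\sigma}\le2g_{x,\sigma}$. Moreover, $\psi(y)$ differs from the quadratic Taylor polynomial of $\psi$ at $x$ by at most $\eta\sigma|y-x|_{x,\sigma}^3$.
\end{lem}

\begin{proof}
We may take $G=I$. Put $v=y-x$, $M(t)=H(x+tv)/\sigma$ and $g(t)=(I+M(t)^2)^{1/2}$. Fix $t$, and use an orthonormal basis in which $M(t)$ and $g(t)$ are diagonal, with entries $m_i$ and $g_i$. Differentiating $g^2=I+M^2$ gives
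\[
|\dot g_{ij}|=\frac{|m_i+m_j|}{g_i+g_j}|\dot M_{ij}|\le|\dot M_{ij}|\le\eta|v|_{g(t)}\sqrt{g_ig_j}.
\]
Hence $\pm\dot g\le k\eta|v|_{g(t)}\,g$. As long as $g(t)\le2g(0)$, the coefficient here is at most $\sqrt2/4<\log2$. By continuity, $\frac12g(0)\le g(t)\le2g(0)$ on $[0,1]$. Thus $|D^3\psi(v,v,v)|\le2^{3/2}\eta\sigma|v|_{x,\sigma}^3$ along the segment, which gives the Taylor estimate.
\end{proof}

We now prove the theorem. We may take $G=I$. Implicit constants depend on $A,J,k,p$.

\step{Nested nets}
For $0\le j\le J$ put $\sigma_j=\eta^{-j}$, and abbreviate the subscript $(x,\sigma_j)$ to $(x,j)$. Then
\[
g_{x,0}=g_x,\qquad I\le g_{x,J}\le2I,\qquad g_{x,j+1}\le g_{x,j}\le\eta^{-1}g_{x,j+1}.
\]
Call $j<J$ \emph{critical} for $x$ if $H(x)$ has an eigenvalue with modulus in $(\sigma_j,\sigma_{j+1})$. There are at most $k$ such $j$. After splitting $P$ into $2^J$ parts, we may assume that they are the same for all $x\in P$.

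Let $P_0=P$, and let $P_{j+1}$ be a net of $P_j$ for the field $g_{x,j+1}$. Then $\#P_J\lesssim1$. Put $f_{x,0}=f_x$, and let $f_{z,j+1}$ be the sum of $f_{x,j}$ over the children $x$ of $z$. By Lemma \ref{lem:slow} and induction, $f_{x,j}$ has spectrum in
\[
N_1^\psi(\{y\in\Omega:|y-x|_{x,j}\le A_j\}),\qquad A_0=A,\quad A_{j+1}=\tfrac12+\sqrt2A_j.
\]

\step{One step}
We claim that for $z\in P_{j+1}$, with the sum taken over its children,
\begin{equation}\label{eq:onestep}
\|f_{z,j+1}\|_p\lesssim L_j\Big(\sum_x\Big(\frac{\det g_{x,j}}{\det g_{z,j+1}}\Big)^{\frac{p-2}4}\|f_{x,j}\|_p^p\Big)^{1/p},
\end{equation}
where $L_j=\eta^{-k/2}$ if $j$ is critical and $L_j=\eta^{-1/J}$ otherwise. Since $\prod_jL_j\le\eta^{-k^2/2-1}$ and the weights telescope, this proves the theorem.

Each child satisfies $|x-z|_{z,j}\le\eta^{-1/2}$, so $g_{x,j}\sim g_{z,j}$ by Lemma \ref{lem:slow}. The children are therefore $\gtrsim1$-separated in the single norm $|\cdot|_{z,j}$, and there are $O(\eta^{-k/2})$ of them. The weights in \eqref{eq:onestep} are $\gtrsim1$, so H\"older's inequality settles the critical case.

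Suppose $j$ is not critical. Order the eigenvalues of $H(z)$ so that $|\lambda_i|\ge\sigma_{j+1}$ for $i\le s$ and $|\lambda_i|\le\sigma_j$ for $i>s$. Then $s\le r$. In an eigenbasis, make the affine change of variables
\[
u=g_{z,j+1}^{1/2}(y-z),\qquad t'=\sigma_{j+1}^{-1}\big(t-\psi(z)-\nabla\psi(z)\cdot(y-z)\big).
\]
On the spectra of the children we have $|u|\lesssim1$. Lemma \ref{lem:slow} and the bound $\sigma_{j+1}^{-1}\le\eta$ give
\[
t'=\frac12\sum_{i\le s}a_iu_i^2+O(\eta),\qquad a_i=\frac{\lambda_i}{(\sigma_{j+1}^2+\lambda_i^2)^{1/2}},
\]
because $|a_i|\le\eta$ for $i>s$. For $i\le s$ we have $|a_i|\sim1$.

In these coordinates $g_{z,j}$ is diagonal, with entries $\sim\eta^{-1}$ for $i\le s$ and $\sim1$ for $i>s$. So the spectra of the children project into boundedly overlapping balls of radius $O(\eta^{1/2})$ in the variables $u_1,\dots,u_s$. Also $\det g_{x,j}/\det g_{z,j+1}\sim\eta^{-s}$. Now \eqref{eq:onestep} follows from Theorem \ref{thm:BD} and cylindrical decoupling. If $s=0$, there are only $O(1)$ children. \qed

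\section{Decoupling for semialgebraic sets}\label{sec:semi}

\subsection{The setup}
In this section $K=\delta^{-\gamma}$ for some fixed $\gamma>0$, and $w,\tau$ lie in $[\delta^{O(1)},1]$. A set or map is \emph{tame} if it is semialgebraic, with complexity bounded independently of $\delta$ and of all real coefficients. We use the facts in Section \ref{sec:tame} freely.

\step{Notation}
Implicit constants, complexity bounds and the required smallness of $\delta$ may depend on $n,p,\eps,\gamma$ and on the complexities and implicit constants in the hypotheses. In contrast, an exponent $C$ in $K^C$ \emph{depends only on $n$}. It may change from line to line. Any implicit constant can be absorbed into a factor of $K$.

\begin{defn}\label{def:admissible}
A \emph{system} $(X,G,\phi)$ consists of a tame set $X\sub\R^k$, a tame field $G$ of positive definite forms on $X$, and a tame map $\phi:\R^k\to\R^l$. If $l=0$ we omit $\phi$, and $N_1^\phi(E)$ means $E$. Put $E(x)=\{y:|y-x|_{G(x)}\le1\}$. The system is \emph{$(V,K,w)$-admissible} if:
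\begin{enumerate}[label=(A\arabic*)]
\item $G(x)\sim G(y)$ whenever $E(x)\cap E(y)\ne\emptyset$;
\item $\bigcup_{x\in X}E(x)$ has measure at most $V$ and diameter $O(1)$;
\item $G(x)\le w^{-2}I$ for all $x\in X$;
\item if $P\sub X$ is $\frac12$-separated and $f_x$ has spectrum in $N_1^\phi(E(x))$, then
\[
\Big\|\sum_{x\in P}f_x\Big\|_p\le K\Big(\sum_{x\in P}\Big(\frac V{|E(x)|}\Big)^{\frac p2-1}\|f_x\|_p^p\Big)^{1/p}.
\]
\end{enumerate}
\end{defn}

Admissibility survives increasing $V$ or $K$, decreasing $w$, and passing to a tame subset of $X$. By (A2), $G\gtrsim I$. By (A1), the ellipsoids centred on a $\frac12$-separated set $P$ have bounded overlap, so
\begin{equation}\label{eq:packing}
\sum_{x\in P}|E(x)|\lesssim V.
\end{equation}

\subsection{Control at most points}

\begin{lem}\label{lem:generic}
Let $\psi:\R^k\to\R$ be tame, $a\ge2$ and $L\ge1$. Outside a set of measure $O(L^{-1}\log a)$, the function $\psi$ is $(I,O(L))$-controlled at every point of $\B(0,1)$ where $\|D^2\psi\|\le a$.
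\end{lem}

\begin{proof}
Choose tame eigenvalues $\lambda_i$ and tame orthonormal eigenvectors $e_i$ of $H=D^2\psi$. Off a closed null set, $\psi$ is $C^3$ and these are $C^1$. By Lemma \ref{lem:variation}, after discarding a set of the stated measure we have
\[
|\nabla e_i|\lesssim L,\qquad|\nabla\lambda_i|\le L(1+|\lambda_i|)
\]
at the points in question. Differentiate $He_j=\lambda_je_j$ in the direction $e_i$ and pair with $e_m$. This gives
\[
D^3\psi(e_i,e_j,e_m)=(\partial_{e_i}\lambda_j)\,e_j\cdot e_m+(\lambda_j-\lambda_m)(\partial_{e_i}e_j)\cdot e_m,
\]
which is $O(L(1+|\lambda_j|+|\lambda_m|))$.

The left side is symmetric in the three indices, so we may arrange that $|\lambda_i|\ge|\lambda_j|\ge|\lambda_m|$. For $\sigma\ge1$ put $g_i=(1+\lambda_i^2/\sigma^2)^{1/2}$. Then
\[
|D^3\psi(e_i,e_j,e_m)|\lesssim L(1+|\lambda_j|)\lesssim L\sigma g_j\le L\sigma\sqrt{g_ig_jg_m}.
\]
Expanding $v_1,v_2,v_3$ in the eigenbasis finishes the proof.
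\end{proof}

\subsection{Adding a coordinate}

\begin{prop}\label{prop:refine}
Let $(X,G,\phi)$ be $(V,K,w)$-admissible and let $\tau\le w$. Let $\psi:\R^k\to\R$ be tame, with $|\nabla\psi|\le\tau^{-1}$ and $\operatorname{rank}D^2\psi\le r$ almost everywhere. Assume $p\le p_r$. Then there are a tame $X'\sub X$ with $|X\setminus X'|\le V/K$, and a field $G'\ge G$ on $X'$, such that
\[
(X',G',(\phi,\psi))\quad\text{is}\quad\big(V,K^C,K^{-C}\sqrt{w\tau}\big)\text{-admissible}.
\]
For $x\in X'$, the new ellipsoid $E'(x)$ lies in $X$, the function $\psi$ is $C^3$ near $E'(x)$, and
\begin{equation}\label{eq:hessbound}
\pm D^2\psi\le2G'(x)\quad\text{on }E'(x).
\end{equation}
\end{prop}

\begin{proof}
Write $H=D^2\psi$ and $\Omega_x=\{y:|y-x|_{G(x)}\le K^{-2}\}$. Let $X'$ consist of the $x\in X$ such that $\Omega_x\sub X$ and, at every $y\in\Omega_x$,
\begin{equation}\label{eq:good}
\psi\text{ is }(G(x),K^3)\text{-controlled},\qquad\|H(y)G(x)^{-1/2}\|\le K^3/\tau.
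\end{equation}
This is a first-order condition, so $X'$ is tame.

\step{The discarded set}
Take a net of $X$, and fix a point $z$ in it. Put $A=G(z)^{-1/2}$, and use the coordinates $y=z+Au$, in which $E(z)$ is the unit ball.

Apply Lemma \ref{lem:variation}(ii) to the functions $u\mapsto(\partial_i\psi)(z+Au)$. It shows that $\|HA\|\lesssim K^2/\tau$ outside a set of measure $O(K^{-2})$. Where this holds, $\|AHA\|\le\delta^{-O(1)}$. By Lemma \ref{lem:generic}, outside a tame set $S$ of measure $O(K^{-2}\log\delta^{-1})$ we have both this bound and $(G(z),O(K^2))$-control. Add $\partial X\cap E(z)$ to $S$. By Lemma \ref{lem:variation}(i), the $O(K^{-2})$-neighbourhood of $S$ obeys the same measure bound.

If $x$ is a child of $z$ outside that neighbourhood, then $G(x)\sim G(z)$ and $\Omega_x\sub E(z)\setminus S$. The set $\Omega_x$ is connected and misses $\partial X$, so it lies in $X$. Thus $x\in X'$. Summing over $z$ with \eqref{eq:packing} gives $|X\setminus X'|\lesssim K^{-2}(\log\delta^{-1})V$. This is at most $V/K$ for small $\delta$.

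\step{The new field}
Put $G_1=K^8G$ and $G'(x)=\br{H(x)}_{G_1(x)}$. Then $E'(x)\sub\Omega_x\sub E(x)$, which gives (A2). On $\Omega_x$ the function $\psi$ is $(G_1(x),K^{-1})$-controlled. By Lemma \ref{lem:slow},
\[
\tfrac12G'(x)\le\br{H(y)}_{G_1(x)}\le2G'(x)\qquad(y\in E'(x)).
\]
This gives \eqref{eq:hessbound}. If $y\in E'(x)\cap E'(x')$, then $G_1(x)\sim G_1(x')$, so the last display and \eqref{eq:stable} give $G'(x)\sim G'(x')$. This is (A1). Finally, \eqref{eq:bracket} and \eqref{eq:good} give
\[
(G')^2\le K^8w^{-2}(G_1+HG_1^{-1}H)\le2K^{16}(w\tau)^{-2}I,
\]
which yields (A3).

\step{The decoupling inequality}
Let $P\sub X'$ be $\frac12$-separated for $G'$. Let $P_1$ be a net of $P$ for $G_1$, and let $P_2$ be a net of $P_1$ for $G$. Suppose $x\in P$ has parent $y\in P_1$, whose parent is $z\in P_2$. Then $G(x)\sim G(y)\sim G(z)$, and so
\[
E'(x)\sub\Omega_y\sub E(z),\qquad G'(x)\sim\br{H(x)}_{G_1(y)}.
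\]
We decouple in three stages.

First apply (A4) for the old system to $P_2$, cylindrically in the coordinate of $\psi$. Each $z$ has $O(K^{4k})$ children in $P_1$, which we separate by H\"older's inequality. Then, for each $y\in P_1$, apply Theorem \ref{thm:hessian} on $\Omega_y$, with the form $G_1(y)$ and $\eta=K^{-1}$, cylindrically in the coordinates of $\phi$. Its hypotheses hold with $A,J=O(1)$, by \eqref{eq:good}. Its weight is $\lesssim(|E(z)|/|E'(x)|)^{p/2-1}$. Multiplying this by $(V/|E(z)|)^{p/2-1}$ gives (A4) with constant $K^C$.
\end{proof}

\subsection{Covering most of a tame set}

\begin{prop}\label{prop:fill}
Let $X\sub[-1,1]^k$ be tame, $k\ge1$, $p\le p_{k-1}$ and $\delta\le w\le1$. Then $X$ is the union of the following tame sets:
\begin{itemize}
\item a \emph{thin} set, contained in $N_w(Z)$ for a compact tame $Z$ with $\dim Z<k$;
\item a \emph{small} set, of measure $O(|X|/K)$;
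\item $O(1)$ sets $X_i$, each carrying a $(K^C|X|,K^C,K^{-C}w)$-admissible system $(X_i,G_i)$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\partial X$ into $Z$ and assume that $X$ is open. If $k=1$, then $X$ consists of $O(1)$ intervals. Those shorter than $w$ are thin. On any other interval $I$ take the constant form $|I|^{-2}$, for which separated sets have $O(1)$ points. Now let $k\ge2$, and induct on $k$.

\step{Reduction to the region near a graph}
Let $\rho(x)$ be the largest $\rho$ for which all $k$ open coordinate segments $(x-\rho e_i,x+\rho e_i)$ lie in $X$. One of their endpoints then lies in $\partial X$, so $\{\rho\le w\}$ is thin.

Split the rest of $X$ into $O(1)$ tame sets $S$. On each we require $h/K<\rho\le h$ for some $h\in[w,1]$, and that a fixed one of the endpoints lies in $\partial X$. After permuting and reflecting coordinates, this endpoint is $x+\rho(x)e_k$. Write $x=(x',x_k)$. Each vertical line meets $X$ in $O(1)$ intervals. Splitting $S$ according to which of them contains $x$, we get
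\[
x_k+\rho(x)=g(x')\quad\text{on }S
\]
for a tame function $g$.

Let $\pi_i$ be the projection along $e_i$. A line parallel to $e_i$ that meets $S$ meets $X$ in length at least $h/K$. Hence $|\pi_iS|\le K|X|/h$. If $i<k$, then on the part of such a line inside $S$, the function $g$ takes values in an interval of length $h$ and has $O(1)$ monotone pieces. Therefore
\[
\int_S|\partial_ig(x')|\,dx\lesssim h|\pi_iS|\le K|X|.
\]
So we may move to the small set those points of $S$ where $g$ is not differentiable or $|\nabla g|>K^2$.

Let $S'=\pi_kS$ for the remaining $S$, and set $g=0$ off $S'$. Then $|g|\le1$, $|\nabla g|\le K^2$ almost everywhere, and
\begin{equation}\label{eq:lift}
h|S'|\le K|X|,\qquad|S\cap\pi_k^{-1}T|\le h|T|\quad\text{for tame }T\sub S'.
\end{equation}

\step{Flattening the graph}
Apply the induction hypothesis to $S'$, with $K^2$ in place of $K$. Its thin set lifts to a thin subset of $S$. By \eqref{eq:lift}, its small set lifts to a small subset of $S$.

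Each remaining piece carries a $(V,K^C,K^{-C}w)$-admissible system, where $V=K^C|S'|$ and $C\ge2$. Apply Proposition \ref{prop:refine} with $\psi=g/(4h)$, $\tau=K^{-C}w$, $r=k-1$, and $K^{C+2}$ in place of $K$. The discarded set again lifts to a small set. We obtain an admissible system $(S'',G',\psi)$, with ellipsoids $E'$, such that
\begin{equation}\label{eq:grad}
|(\nabla g(y')-\nabla g(x'))\cdot v|\le8h|v|_{G'(x')}\qquad(y'\in E'(x')).
\end{equation}

\step{Lifting the system}
On $S\cap\pi_k^{-1}S''$ define
\[
|(v,s)|_{G(x)}^2=K^2|v|_{G'(x')}^2+h^{-2}(s-\nabla g(x')\cdot v)^2.
\]
By \eqref{eq:grad}, $G(x)\sim G(y)$ whenever $E'(x')$ meets $E'(y')$. This gives (A1). Also
\begin{equation}\label{eq:inside}
E(x)\sub N_{3h}^g\big(\{y':|y'-x'|_{G'(x')}\le K^{-1}\}\big).
\end{equation}
So the union of these ellipsoids has measure at most $6hV\le K^C|X|$, which gives (A2). Condition (A3) follows from $h\ge w$ and $|\nabla g(x')|\le K^2$.

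For (A4), let $P$ be $\frac12$-separated, and take a net of $\pi_kP$ for $G'$. Consider the points $x\in P$ whose projections have a given parent $z$. Their forms are comparable, and they lie in a set of diameter $O(K)$ for these forms. So there are $O(K^k)$ of them. By \eqref{eq:inside}, their ellipsoids lie in $N_{4h}^g(E'(z))$, which becomes $N_1^\psi(E'(z))$ after dilating the last variable.

Now apply (A4) for $(S'',G',\psi)$, followed by H\"older's inequality. Since $|E(x)|\lesssim h|E'(z)|$, we have $V/|E'(z)|\lesssim hV/|E(x)|$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We induct on $k$. If $k=0$, use a cube around each of the $O(1)$ points of $Y$. If $\delta\gtrsim1$, use grid cubes. So let $k\ge1$ and let $\delta$ be small.

The conclusion is stable under unions of $O(1)$ sets. By fact (T4) in Section \ref{sec:tame}, we may therefore assume that $Y$ is the graph of a tame $C^1$ map $\phi:X_0\to\R^{n-k}$, with $X_0$ open and $|\nabla\phi|\lesssim1$. If $k=n$, this means $Y=X_0$. Extend $\phi$ by zero. Put
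\[
K=\delta^{-\gamma},\qquad w=K^{C_*}\delta,
\]
where $C_*=C_*(n)$ is large and $\gamma=\gamma(n,\eps)$ is small.

\subsubsection{One round}
Let $X\sub X_0$ be tame, and apply Proposition \ref{prop:fill}. To each resulting system apply Proposition \ref{prop:refine} successively with
\[
\psi=\phi_j/(K\delta)\quad(1\le j\le n-k),\qquad\tau=\delta,\qquad r=k.
\]
Each time, replace $K$ in that proposition by a power $K^C$ large enough that the discarded measure is at most $|X|/K$. If $k=n$, apply it once with $\psi=0$ and $r=0$, and then drop the extra coordinate by testing on tensor products.

The ratio of the width parameter to $\delta$ starts at $K^{C_*-C}$. Each application takes its square root and divides by $K^C$. If $C_*$ is large enough, it stays above $K^2$. We obtain $O(1)$ systems $(X_i,G,\phi/(K\delta))$ that are $(K^C|X|,K^C,K^2\delta)$-admissible, with $E(x)\sub X_0$. If $\ell_x$ is the affine Taylor polynomial of $\phi$ at $x$, then \eqref{eq:hessbound} gives
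\begin{equation}\label{eq:taylor}
|\phi(y)-\ell_x(y)|_\infty\le K\delta|y-x|_{G(x)}^2\qquad(y\in E(x)).
\end{equation}

Split each $X_i$ into $O(1)$ tame parts, on each of which $v/K<|E(x)|\le v$ for some $v$. Move the parts of measure at most $|X|/K$ to the small set. Each remaining part, still called $X_i$, satisfies
\begin{equation}\label{eq:large}
|X_i|>|X|/K.
\end{equation}
The small set is tame and has measure at most $K^{-1/2}|X|$.

\subsubsection{Exhaustion}
Start with $X=X_0$, and repeat the round on the small set. After $O(1/\gamma)$ rounds, the small set is too small to contain a ball of radius $\delta$. It then lies within $\delta$ of its own boundary, so it is thin.

The number of rounds does not depend on any complexity bound. Hence all the sets produced are tame, and
\[
X_0\sub N_w(Z)\cup\bigcup_iX_i,
\]
with $O(1)$ pieces $X_i$ as above and a compact tame $Z\supseteq\partial X_0$ of dimension less than $k$.

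\subsubsection{The parallelograms}
Fix a piece $X_i$, with its associated $X$, $G$ and $v$. Let $P$ be a net of $X_i$ for $K^2G$. With a large constant $C_1$, let $\cR_i$ consist of
\[
R_x=\{(y,t):|KG(x)^{1/2}(y-x)|_\infty\le1,\ |t-\ell_x(y)|_\infty\le C_1\delta\},\qquad x\in P.
\]
A vector of length $\delta$ has norm at most $K^{-1}$ for $K^2G(x)$. With \eqref{eq:taylor} and $|\nabla\phi|\lesssim1$, this shows that the $R_x$ have width at least $\delta$ and cover the $\delta$-neighbourhood of the graph over $X_i$. Their volumes agree within a factor of $K$.

Let $1\le\mu\le K^{1/2}$. By \eqref{eq:taylor},
\[
\mu R_x\sub N^\phi_{O(\mu\delta)}\big(\{y:|y-x|_{G(x)}\le\sqrt k\,\mu/K\}\big).
\]
This gives (a). By (A1) and separation, the $\mu R_x$ have overlap $O(\mu^k)$, which gives (b).

For (c), take a net of $P$ for $G$. Each $z$ in it has $O(K^k)$ children $x$, and $\mu R_x\sub N^\phi_{K\delta}(E(z))$ for these. Since the $E(x)$ with $x\in P$ cover $X_i$, \eqref{eq:large} gives $\#P\ge|X|/(Kv)$. Thus every ratio $V/|E(z)|$ in (A4) is at most $K^C\#P$. By (A4) and H\"older's inequality,
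\[
\Dec_{p,p}(\mu\cR_i)\le K^C.
\]

If $\mu>K^{1/2}$, then $\delta^{-1}\le\mu^{2/\gamma}$. In that case (a), (b) and (c) hold trivially for $\cR_i$, because $\#P\lesssim\delta^{-k}$ and the $R_x$ have bounded diameter.

\subsubsection{The thin part}
Let $d(y)=\operatorname{dist}(y,Z)$. For integers $0\le j\le K^{C_*}$ put
\[
Y_j=\{(y,t)\in\overline Y:d(y)=j\delta\}.
\]
These sets are uniformly tame. They have dimension less than $k$, since level sets of $d$ have empty interior and $\dim(\overline Y\setminus Y)<k$.

Given $y\in X_0\cap N_w(Z)$, move along a segment towards a nearest point of $Z$. The function $d$ decreases at unit speed, and the segment stays in $X_0$ before its endpoint. Since $|\nabla\phi|\lesssim1$, the point $(y,\phi(y))$ lies within $O(\delta)$ of some $Y_j$.

Apply the induction hypothesis to each $Y_j$, at a suitable scale $O(\delta)$ and with $\eps/2$. The resulting families cover what remains of $N_\delta(Y)$, and they satisfy (a) and (d). Since $d$ is $1$-Lipschitz, (a) for $Y_j$ shows that any point lies in a $\mu$-dilate from only $O(B(\mu))$ of these families. This gives (b).

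Altogether, the sum in (c) is $\lesssim\mu^{O(1)}(K^C+K^{C_*}\delta^{-\eps/2})$. The exponents $C$ and $C_*$ depend only on $n$, so a small enough $\gamma$ closes the induction. \qed

\subsection{Proof of Corollary \ref{cor:smooth}}
Assume $\eps<1$. Tile $[-1,1]^k$ by cubes $Q$ of side $h\sim\delta^{\eps/(2k)}$. Let $T_Q$ be a Taylor polynomial of degree $O_k(1/\eps)$ with $|\phi-T_Q|\le\delta/2$ on $3Q$. By \eqref{eq:trivial}, we may treat the cubes separately at a cost of $O(\delta^{-\eps/2})$.

After a translation, apply Theorem \ref{thm:main} to the graph of $T_Q$ over $Q$, with $\eps/2$ and at scale $M\delta$. Here $M$ is a large integer. For each resulting $R$, take a concentric ellipsoid with $R\sub\mathcal E\sub\sqrt nR$. Let $\pi$ be the projection to $\R^k$. Choose a concentric parallelogram with $\pi\mathcal E\sub\omega\sub\sqrt k\,\pi\mathcal E$. These $\omega$ cover $Q$ and have width at least $M\delta$.

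The centres of the fibres of $\pi|_{\mathcal E}$ form the graph of an affine map $\ell$. The graph of $\ell$ over $\mu\omega$ lies in $n\mu R$. By (a), for a small constant $c>0$ and $\mu\le\delta^{-c}$,
\[
\mu\omega\sub3Q,\qquad|T_Q-\ell|\lesssim B(n\mu)M\delta\ \text{ on }\mu\omega.
\]
Since $R$ has width at least $M\delta$, it follows that $N^\phi_{\mu\delta}(\mu\omega)\sub\mu'R$ with $\mu'\lesssim B(n\mu)$. The overlap and decoupling bounds in Definition \ref{def:cover} now follow from (b) and (c). For $\mu>\delta^{-c}$ they are trivial, as there are $O(\delta^{-k})$ parallelograms.

Finally, cut each $\omega$ into $M^k$ congruent pieces similar to it. These have width at least $\delta$. By Section \ref{sec:poly}, on each piece $T_Q$ is within $O(M\delta/M^2)$ of an affine map, with a constant independent of $M$. For large $M$ the pieces are $(\phi,\delta)$-flat. This cutting changes only the constants. \qed

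\section{Decoupling for convex hypersurfaces}\label{sec:convex}

\subsection{The setup}
Let $\phi$ be a polynomial of degree at most $d$ that is convex on a convex body $\Omega\sub\R^k$. For $x\in\Omega$ and $t>0$ put
\[
\beta(x,y)=\phi(y)-\phi(x)-\nabla\phi(x)\cdot(y-x),\qquad S(x,t)=\{y\in\Omega:\beta(x,y)\le t\}.
\]
Each cap $S(x,t)$ is a convex body, on which $0\le\beta(x,\cdot)\le t$. By Section \ref{sec:poly}, there is $C_0=C_0(k,d)\ge1$ such that $\beta(y,z)\le C_0t$ for all $y,z\in S(x,t)$. Consequently, for points of $\Omega$,
\begin{equation}\label{eq:quasi}
\beta(y,x)\le C_0\beta(x,y),\qquad\beta(x,z)\le C_0^2\max(\beta(x,y),\beta(y,z)).
\end{equation}

Call $P\sub\Omega$ a \emph{$\delta$-packing} if the caps $S(x,\delta)$, $x\in P$, are disjoint. Convexity gives $S(x,\lambda t)\sub x+\lambda(S(x,t)-x)$ for $\lambda\ge1$. Comparing volumes and using \eqref{eq:quasi}, we find that a $\delta$-packing satisfies
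\begin{equation}\label{eq:count}
\#(P\cap S(z,t))\lesssim(t/\delta)^k\qquad(t\ge\delta).
\end{equation}

\subsection{Statement for polynomials}

\begin{prop}\label{prop:convex}
Fix $k,d$, $\mu\ge1$, $\eps>0$ and $2\le p\le p_k$. Suppose $\beta\le1$ on $\Omega\times\Omega$ and $0<\delta\le1$. If $P$ is a $\delta$-packing and $f_x$ has spectrum in $N^\phi_{\mu\delta}(S(x,\mu\delta))$, then
\[
\Big\|\sum_{x\in P}f_x\Big\|_p\lesssim_{k,d,\mu,\eps,p}\delta^{-\eps}\Big(\sum_{x\in P}\|f_x\|_p^2\Big)^{1/2}.
\]
\end{prop}

Let $\cD(\delta)$ be the supremum, over all such data, of the left side divided by $(\sum\|f_x\|_p^2)^{1/2}$. By \eqref{eq:count}, $\cD(\delta)\lesssim\delta^{-k/2}$.

Suppose $P'\sub P\cap S(z,t)$ and $t\ge\mu\delta$. The caps $S(x,\mu\delta)$, $x\in P'$, then lie in $\Omega'=S(z,C_0^2t)$, and $\beta\le C_0^3t$ on $\Omega'\times\Omega'$. Replacing $(\Omega,\phi)$ by $(\Omega',\phi/(C_0^3t))$ gives
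\begin{equation}\label{eq:rescale}
\Big\|\sum_{x\in P'}f_x\Big\|_p\le\cD\Big(\frac\delta{C_0^3t}\Big)\Big(\sum_{x\in P'}\|f_x\|_p^2\Big)^{1/2}.
\end{equation}

By John's theorem and affine invariance we may \emph{normalise} the data, so that $\B(0,1)\sub\Omega\sub\B(0,k)$ and $\phi=\beta(0,\cdot)$. Then $\phi$ lies in the compact set $\mathcal K$ of polynomials of degree at most $d$ bounded by $1$ on $\B(0,1)$.

\subsection{Proof of Proposition \ref{prop:convex}}

\subsubsection{Envelopes of hyperplanes}
We first run the Pramanik--Seeger iteration for a general family of hyperplanes.

\begin{lem}\label{lem:envelope}
Let $U\sub\R^r$ and $\B_0\sub\R^k$ be closed balls, and let $F(y,t;u)=t-\xi(u)\cdot y-c(u)$ with $\xi,c$ smooth. Assume that $D\xi$ is injective on $U$ and that $D_u^2F>0$ on $\B_0\times U$. Fix $A\ge1$ and put
\[
\theta_u=\{(y,t):y\in\B_0,\ |F(y,t;u)|\le A\sigma,\ |\nabla_uF(y,t;u)|\le A\sigma^{1/2}\}.
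\]
If $\Lambda\sub U$ is $\sigma^{1/2}$-separated and $p\le p_r$, then $\Dec_{p,2}(\{\theta_u\}_{u\in\Lambda})\lesssim_\eps\sigma^{-\eps}$ for every $\eps>0$.
\end{lem}

\begin{proof}
The case $r=0$ is trivial. Fix a large integer $J$, and choose $\eta$ so that $\eta^{-1/2}$ is an integer and $\eta^J\sim\sigma$. At a cost of $O(\eta^{-k-r})$, we may confine $u$ to a cube of side $\eta$ and, by a smooth partition of unity, confine $y$ to a ball of radius $\eta$. There $D_u^2F=H_0+O(\eta)$ for a constant matrix $H_0\sim I$.

Consider a subcube of side $\rho=\eta^{j/2}$, where $2\le j<J$, and fix $u_0\in\Lambda$ in it. Let $u\in\Lambda$ be in the same subcube and let $\zeta\in\theta_u$. Put $v=u_0-u$, $a=\nabla_uF(\zeta;u)$ and $b=\nabla_uF(\zeta;u_0)$. Since $\sigma\lesssim\eta\rho^2$, Taylor's formula gives
\[
b=a+H_0v+O(\eta\rho),\qquad F(\zeta;u_0)=a\cdot v+\tfrac12v^TH_0v+O(\eta\rho^2).
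\]
Therefore
\[
b=H_0v+O(\eta^{1/2}\rho),\qquad F(\zeta;u_0)=\tfrac12b^TH_0^{-1}b+O(\eta\rho^2).
\]

The map $\zeta\mapsto(b/\rho,F(\zeta;u_0)/\rho^2)$ is an affine surjection onto $\R^{r+1}$. By Theorem \ref{thm:BD} and cylindrical decoupling, we pass in $\ell^2$ to subcubes of side $\eta^{1/2}\rho$ at cost $O(\eta^{-1/J})$. The last cubes contain $O(1)$ points of $\Lambda$. The total cost is $O(\sigma^{-(k+r+1)/J})$.
\end{proof}

\subsubsection{One stratum}
Write $T_\chi$ for the Fourier multiplier operator with symbol $\chi$.

\begin{lem}\label{lem:patch}
Let $\phi_0\in\mathcal K$. Let $Z\sub\B(0,k)$ be a smooth submanifold on which $D^2\phi_0\ge0$ and $\nabla\phi_0|_Z$ has locally constant rank. Each $z_0\in Z$ has a relatively open neighbourhood $Z_0\sub Z$ and a constant $A\ge1$ such that the following holds for all small $\sigma$.

For any normalised data with $\|\phi-\phi_0\|_{C^1(\B(0,k))}\le\sigma$ and $\mu\delta\le\sigma$, there is $\chi\in C_c^\infty(\R^{k+1})$, equal to $1$ on $N_\sigma^\phi(\Omega\cap N_\sigma(Z_0))$, with $\|T_\chi\|_{p\to p}\le A\sigma^{-k}$ and
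\[
\Big\|T_\chi\sum_xf_x\Big\|_p\le A\sigma^{-\eps/2}\,\cD\Big(\frac\delta{A\sigma}\Big)\Big(\sum_x\|f_x\|_p^2\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
Implicit constants may depend on $\phi_0$, $Z$ and $z_0$.

\step{The tangent hyperplanes}
By the rank theorem, $Z$ has a chart $z(u,v)$ near $z_0$, with $u\in\R^r$ and $r\le k$, in which $\nabla\phi_0(z(u,v))=\xi(u)$ and $D\xi$ is injective. The function $c=\phi_0(z)-\xi\cdot z$ satisfies $\nabla_vc=0$ and $\nabla_uc=-(D\xi)^Tz$. So $F=t-\xi(u)\cdot y-c(u)$ obeys
\[
\nabla_uF=-(D\xi)^T(y-z(u,v)).
\]
At the point $(y,t)=(z,\phi_0(z))$ with $z=z(u,v)$, we thus have
\[
F=0,\qquad\nabla_uF=0,\qquad D_u^2F=(\partial_uz)^TD^2\phi_0(z)\,\partial_uz.
\]
The last matrix is positive definite, because $D^2\phi_0(z)\ge0$ and $D^2\phi_0(z)\partial_uz=D\xi$ is injective. Hence Lemma \ref{lem:envelope} applies on small balls $U$ and $\B_0$ centred at $u(z_0)$ and $z_0$. Take $Z_0$ inside the chart, with $Z_0\sub\frac14\B_0$ and $u(Z_0)\sub U$.

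\step{The multiplier}
Let $Z_1=Z_0\cap N_\sigma(\Omega)$, and let $\Lambda$ be a maximal $\sigma^{1/2}$-separated subset of $u(Z_1)$. For $u\in\Lambda$ put
\[
\psi_u(y,t)=b_1(y)\,b_2\Big(\frac{F(y,t;u)}{A_1\sigma},\frac{\nabla_uF(y,t;u)}{A_1\sigma^{1/2}}\Big).
\]
Here $b_1$ and $b_2$ are fixed smooth bumps, supported in $\B_0$ and $\B(0,1)$ respectively, and equal to $1$ on the concentric balls of half the radius. Each factor is a fixed bump composed with an affine map, so $\|T_{\psi_u}\|_{p\to p}\lesssim1$.

Every point of $N_\sigma^\phi(\Omega\cap N_\sigma(Z_0))$ is within $O(\sigma)$ of $(z,\phi_0(z))$ for some $z\in Z_1$. If $A_1$ is large, Taylor's formula in $u$ shows that some $\psi_u$ equals $1$ there. Since $D_u^2F>0$, it also gives
\begin{equation}\label{eq:growth}
F(\zeta;u)\ge c_1|u-u'|^2-O(\sigma)\qquad(\zeta\in\operatorname{supp}\psi_{u'}),
\end{equation}
with a constant $c_1>0$. So each support meets only $O(1)$ others.

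Order $\Lambda$, and put $\chi_u=\psi_u\prod_{u'<u}(1-\psi_{u'})$. Only $O(1)$ factors matter in each product, so $\|T_{\chi_u}\|_{p\to p}\lesssim1$. The function $\chi=\sum_u\chi_u=1-\prod_u(1-\psi_u)$ has the first two required properties.

\step{The estimate}
Each $u\in\Lambda$ comes from a point of $Z_1$. Choose $y_u\in\Omega$ within $\sigma$ of that point. Then
\[
F(y,t;u)=\beta(y_u,y)+O(\sigma)\quad\text{on }N_\sigma^\phi(\Omega).
\]
Let $P_u$ be the set of $x\in P$ for which the spectrum of $f_x$ meets $\operatorname{supp}\psi_u$. For $x\in P_u$, \eqref{eq:quasi} gives $S(x,\mu\delta)\sub S(y_u,O(\sigma))$. Thus $F(\cdot\,;u)=O(\sigma)$ on the whole spectrum of $f_x$. By \eqref{eq:growth}, each $x$ lies in only $O(1)$ of the sets $P_u$.

Lemma \ref{lem:envelope} now gives
\[
\Big\|T_\chi\sum_xf_x\Big\|_p\lesssim\sigma^{-\eps/2}\Big(\sum_{u\in\Lambda}\Big\|\sum_{x\in P_u}f_x\Big\|_p^2\Big)^{1/2}.
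\]
Apply \eqref{eq:rescale} to each $P_u$, with $t=A\sigma/C_0^3$ and $A$ large.
\end{proof}

\subsubsection{Closing the induction}
Fix $\phi_0\in\mathcal K$ and let $W=\{x\in\B(0,k):D^2\phi_0(x)\ge0\}$. By fact (T5) there are compact sets
\[
\emptyset=W_{-1}\sub W_0\sub\dots\sub W_k=W
\]
such that Lemma \ref{lem:patch} applies to each $W_j\setminus W_{j-1}$.

We choose a finite list of patches $Z^i$, with constants $A_i$ from that lemma and scales $\sigma_i$. Suppose the open $\sigma_i$-neighbourhoods of the patches chosen so far cover $W_{j-1}$. The uncovered part of $W_j$ is a compact subset of $W_j\setminus W_{j-1}$, so finitely many new patches cover it. Choose their scales one at a time, so small that Lemma \ref{lem:patch} applies, $A_i\sigma_i\le\frac12$, and
\begin{equation}\label{eq:choice}
L_iA_i\sigma_i^{-\eps/2}(A_i\sigma_i)^\eps\le2^{-i},\qquad\text{where } L_i=\prod_{i'<i}(1+A_{i'}\sigma_{i'}^{-k}).
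\end{equation}

In the end, the union $O$ of these open neighbourhoods contains $W$. If $\phi$ is close enough to $\phi_0$, then $D^2\phi$ has a negative eigenvalue at each point of the compact set $\B(0,k)\setminus O$. Normalised data with such a $\phi$ therefore have $\Omega\sub O$.

Assume also that $\|\phi-\phi_0\|_{C^1}$ and $\mu\delta$ are at most $\min_i\sigma_i$, and take the multipliers $\chi_i$ from Lemma \ref{lem:patch}. Then $\prod_i(1-\chi_i)$ vanishes on the spectrum of $f=\sum_xf_x$, so
\[
f=\sum_i\Big(\prod_{i'<i}(1-T_{\chi_{i'}})\Big)T_{\chi_i}f.
\]
It follows that
\begin{equation}\label{eq:bootstrap}
\|f\|_p\le\sum_iL_iA_i\sigma_i^{-\eps/2}\,\cD\Big(\frac\delta{A_i\sigma_i}\Big)\Big(\sum_x\|f_x\|_p^2\Big)^{1/2}.
\end{equation}

Finitely many such neighbourhoods of polynomials $\phi_0$ cover $\mathcal K$. So there is $\delta_0>0$ such that, for $\delta<\delta_0$, all normalised data obey one of the inequalities \eqref{eq:bootstrap}. Choose $C$ with $\cD(\delta)\le C\delta^{-\eps}$ on $[\delta_0,1]$. The arguments of $\cD$ in \eqref{eq:bootstrap} lie in $[2\delta,1]$. By \eqref{eq:choice} and induction over dyadic ranges of $\delta$, the same bound holds for all $\delta\le1$. \qed

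\subsection{Proof of Theorem \ref{thm:convex}}
Assume $\eps<1$, and take an integer $M\sim\delta^{-\eps/(4k)}$. Tile $[-1,1]^k$ by cubes $Q$ of side $1/M$. Let $T_Q$ be a Taylor polynomial of degree $O_k(1/\eps)$ with $\|\phi-T_Q\|_{C^2(3Q)}\le\delta^3$. Then $\phi_Q=T_Q+\delta^2|x|^2$ is convex on $\Omega=3Q$ and lies within $\delta/2$ of $\phi$ there. Below, $\beta$ and the caps refer to $\phi_Q$. For small $\delta$ we have $\beta\le1$ on $\Omega\times\Omega$.

Put $\delta_1=cM^2\delta$, with a small constant $c$, and let $P$ be a maximal $\delta_1$-packing contained in $Q$. By \eqref{eq:quasi}, the caps $S_x=S(x,C_0^3\delta_1)$, $x\in P$, cover $Q$. Each contains a ball of radius $\gtrsim\delta_1^{1/2}$.

Choose parallelograms with $c_kR_x\sub S_x\sub R_x$. By Section \ref{sec:poly}, $\beta(x,\cdot)=O(\delta_1)$ on $3R_x$. Hence $3R_x\cap\Omega\sub S(x,\mu_0\delta_1)$ for a constant $\mu_0\ge1$.

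Cut each $R_x$ into $M^k$ congruent pieces $\omega$ similar to it, and keep those that meet $Q$. They have width $\gtrsim\delta^{1/2}$. On each of them $\phi_Q$ is within $O(\delta_1/M^2)$ of an affine function, so they are $(\phi,\delta)$-flat if $c$ is small. For $1\le\mu\le M^{1/2}$ we have $\mu\omega\sub3R_x\cap3Q$, and therefore
\[
N^\phi_{\mu\delta}(\mu\omega)\sub N^{\phi_Q}_{\mu_0\delta_1}(S(x,\mu_0\delta_1)).
\]

The caps on the right have bounded overlap by \eqref{eq:quasi} and \eqref{eq:count}. So the $\mu\omega$ have overlap $O(\mu^k)$. Apply Proposition \ref{prop:convex} with $\mu_0$ and $\eps/2$. Use Cauchy--Schwarz for the $O(M^k)$ cubes and for the $M^k$ pieces of each $R_x$. The total cost is $O(M^k\delta_1^{-\eps/2})=O(\delta^{-\eps})$. For $\mu>M^{1/2}$ both bounds in Definition \ref{def:cover} are trivial, since there are $O(\delta^{-k/2})$ pieces. \qed

\section{Appendix}\label{sec:appendix}

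\subsection{Decoupling for quadrics}

\begin{thm}[Bourgain--Demeter \cite{BD15,BD17}]\label{thm:BD}
Let $Q(u)=\sum_{i=1}^sa_iu_i^2$ with $A^{-1}\le|a_i|\le A$, and let $2\le p\le p_s$ and $0<\eta<1$. Let $\{\theta\}$ be a family of balls of radius $A\eta^{1/2}$ in $\B(0,A)\sub\R^s$, with overlap at most $A$. If $f_\theta$ has spectrum in $N^Q_{A\eta}(\theta)$, then for every $\eps>0$,
\[
\Big\|\sum f_\theta\Big\|_p\lesssim_{A,s,p,\eps}\eta^{-\frac s2(\frac12-\frac1p)-\eps}\Big(\sum\|f_\theta\|_p^p\Big)^{1/p}.
\]
If all $a_i>0$, the left side is also $\lesssim_{A,s,p,\eps}\eta^{-\eps}(\sum\|f_\theta\|_p^2)^{1/2}$.
\end{thm}

The usual statement concerns a tiling by cubes. It implies this one, because each cube meets $O(1)$ balls, each ball meets $O(1)$ cubes, and Fourier projections onto cubes are bounded on $L^p$.

\emph{Cylindrical decoupling} refers to the following fact. Suppose an inequality $\|\sum f_\theta\|_p\le(\sum c_\theta\|f_\theta\|_p^q)^{1/q}$, with $q\le p$, holds for spectra in sets $\theta$. Then it holds for spectra in the preimages of the $\theta$ under any affine surjection. To see this, apply it on slices and use Minkowski's inequality.

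\subsection{Facts about semialgebraic sets}\label{sec:tame}
We refer to \cite{BCR,vdD}. The bounds below are uniform because sets of bounded complexity are fibres of finitely many semialgebraic families.

\begin{enumerate}[label=(T\arabic*)]
\item A set defined by a first-order formula of bounded length from tame sets and real parameters is tame. A tame family of nonempty sets has a tame selection.
\item A tame subset of $\R$ consists of $O(1)$ points and intervals. A tame function of one variable is $C^1$ and monotone on each of $O(1)$ intervals, which cover its domain up to $O(1)$ points.
\item A tame function on $\R^k$ is $C^3$ off a closed tame set of dimension less than $k$. A tame $X\sub\R^k$ has dimension less than $k$ exactly when it has empty interior, and then it is null. Also $\dim\partial X<k$, and $\dim(\overline X\setminus X)<\dim X$ if $X\ne\emptyset$.
\item A tame $Y\sub\R^n$ of dimension at most $k$ is the union of a tame set of dimension less than $k$ and $O(1)$ further sets. After permuting coordinates, each of these is the graph of a tame $C^1$ map on an open subset of $\R^k$, with partial derivatives bounded by $2$.
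\item If $W\sub\R^k$ is compact and semialgebraic and $\Phi$ is a polynomial map, there are compact semialgebraic sets $\emptyset=W_{-1}\sub\dots\sub W_k=W$ such that each $W_j\setminus W_{j-1}$ is a smooth manifold on which $\Phi$ has locally constant rank.
\end{enumerate}

Fact (T4) is a weak form of Kurdyka's decomposition \cite{Kurdyka}. To prove it, cover the $k$-dimensional smooth part of $Y$ by the sets where a given Pl\"ucker coordinate of the tangent plane exceeds, in modulus, half of the largest one. On such a set the corresponding coordinate projection is a local diffeomorphism, and Cramer's rule bounds its inverse. Then take a $C^1$ cell decomposition.

For (T5), define the sets downwards, keeping $\dim W_j\le j$. Stratify $W_j$ into connected analytic semialgebraic manifolds. Let $W_{j-1}$ be the closure of the union of the strata of dimension less than $j$ and the subsets of the $j$-dimensional strata where the rank of $\Phi$ is not maximal.

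Part (i) of the next lemma is an elementary relative of Wongkew's tube estimate \cite{Wongkew}.

\begin{lem}\label{lem:variation}
Let $S\sub\B(0,1)\sub\R^k$ and $h:\B(0,1)\to\R$ be tame, and let $L\ge1$.
\begin{enumerate}[label=(\roman*)]
\item $|N_{1/L}(S)|\lesssim|S|+L^{-1}$.
\item $|\{|h|\le a,\ |\nabla h|>La\}|\lesssim L^{-1}$ for $a>0$.
\item $|\{|h|\le a,\ |\nabla h|>L(1+|h|)\}|\lesssim L^{-1}\log a$ for $a\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
By (T2) and Fubini's theorem, adding the segment $[-L^{-1},L^{-1}]e_i$ to a tame set of diameter $O(1)$ increases its measure by $O(L^{-1})$. Doing this for each $i$ proves (i).

Applying (T2) on lines parallel to $e_i$ gives
\[
\int_{|h|\le a}|\partial_ih|\lesssim a,\qquad\int_{|h|\le a}\frac{|\partial_ih|}{1+|h|}\lesssim\log(1+a).
\]
Chebyshev's inequality then gives (ii) and (iii).
\end{proof}

\subsection{Facts about polynomials}\label{sec:poly}
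By John's theorem, every convex body $S\sub\R^k$ satisfies $c_kR\sub S\sub R$ for some parallelogram $R$. Suppose a polynomial of degree at most $d$ is bounded by $t$ on $S$. In affine coordinates where $R=[-1,1]^k$, the polynomial and all its derivatives are $O_{k,d}(t)$ on $3R$. This follows from the equivalence of norms on a finite-dimensional space.

\end{document}
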